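\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Stability of Wehrl inequalities on compact Lie groups]{Stability of Wehrl inequalities on compact Lie groups with asymptotically sharp rank-dependent constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
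We study the Wehrl entropy in an arbitrary irreducible unitary representation of a compact connected Lie group. We prove that it is minimized exactly by the coherent states, and that the excess entropy is at least $\frac{1}{32(h+1)}$ times the squared trace distance to these states, where $h$ is the Coxeter number (see Theorem 1.1). The constant does not depend on the representation and its order $1/h$ is optimal. It becomes an absolute constant for symmetric powers, exterior powers, half-spin representations and all regular highest weights. Similar estimates hold for the R\'enyi entropies of every real order $p>1$. No suitable isoperimetric inequality is known on a general flag manifold. We use instead a continuous measurement flow, which carries a local estimate over to all states. As an application, Slater determinants and pure fermionic Gaussian states can be tested with a number of copies that is independent of the number of modes (see Theorem 1.4).
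\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the Wehrl entropy inequality on compact Lie groups, together with its stability and the dependence of the stability constant on the group and on the representation.

Let $G$ be a compact connected Lie group with Haar probability measure $dg$. Let $\pi$ be an irreducible unitary representation of $G$ on a space $V$ of dimension $d\ge2$, whose inner product is linear in the second argument. Let $v$ be a unit highest weight vector. The \emph{coherent states} are the elements of
$$\cC=\{e^{i\theta}\pi(g)v:\ g\in G,\ \theta\in\R\}.$$
The Husimi function and the Wehrl entropy of a density matrix $\sigma$ on $V$ are
$$u_\sigma(g)=\la\pi(g)v,\sigma\pi(g)v\ra,\qquad S(\sigma)=-d\int_Gu_\sigma\log u_\sigma\,dg.$$
By Schur's lemma $\int u_\sigma\,dg=1/d$. We identify a unit vector $\psi$ with the pure state $|\psi\ra\la\psi|$.

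Wehrl \cite{We} conjectured that the corresponding entropy on the Heisenberg group is smallest for coherent states. Lieb \cite{Li} proved this and asked the same question for $SU(2)$, and Carlen \cite{Ca} found the cases of equality in Lieb's theorem. The conjecture for general groups (see \cite{Su,LS2}) asserts that $S(\sigma)\ge S(v)$ and, more generally, that
\begin{equation}\label{conj}
\int_G\Phi(u_\sigma)\,dg\le\int_G\Phi(u_v)\,dg
\end{equation}
for convex $\Phi$. Lieb and Solovej \cite{LS1,LS2} proved the following.

\medskip
\textbf{Theorem A.} \textit{Inequality \eqref{conj} holds for all convex $\Phi$ if $G=SU(n)$ and $V=\mathrm{Sym}^m\C^n$.}
\medskip

For other representations, Sugita \cite{Su} extended an argument of Schupp \cite{Sc} and treated the integer moments.

\medskip
\textbf{Theorem B.} \textit{Inequality \eqref{conj} holds for every compact semisimple $G$ and every irreducible $\pi$ if $\Phi(t)=t^p$ with an integer $p\ge2$.}
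\medskip

Stability was first obtained on the Heisenberg group by Frank, Nicola and Tilli \cite{FNT}, and then on $SU(2)$ by Garc\'ia-Ferrero and Ortega-Cerd\`a \cite{GO}. For the representations of Theorem A, Nicola, Riccardi and Tilli \cite{NRT} proved

\medskip
\textbf{Theorem C.} \textit{If $G=SU(n)$ and $V=\mathrm{Sym}^m\C^n$, there is $c_{n,m}>0$ such that}
$$S(\sigma)-S(v)\ge c_{n,m}\min_{x\in\cC}\big\|\sigma-|x\ra\la x|\big\|_1^2 .$$

Theorems A and C rely on special properties of symmetric tensors. The level set method of \cite{Fr,KNOT,FNT,GO} relies on the isoperimetric inequality in the plane or on the sphere. Neither tool is available on a general flag manifold, and Theorem B does not give the entropy, which is a derivative at $p=1$.

\medskip
We need some notation. Fix an invariant inner product on the Lie algebra $\mathfrak g$, and write $\xi\cdot\eta$ for the induced product of weights. Let $\lambda$ be the highest weight and $\varrho$ the half-sum of the positive roots. Let $H_\eta$ be the operator that multiplies vectors of weight $\nu$ by $\eta\cdot\nu$. For a positive root $\alpha$, let $E_\alpha$ and $F_\alpha=E_\alpha^*$ be the raising and lowering operators, normalized by $[E_\alpha,F_\alpha]=H_\alpha$. Put
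$$N=|\lambda|^2-H_\lambda,\qquad A=\sum_{\alpha>0}(\lambda\cdot\alpha)F_\alpha E_\alpha .$$
Both operators annihilate $v$. All weights have length at most $|\lambda|$, so $N$ is positive definite on $v^\perp$. We denote by $\Lambda=\Lambda(\pi)$ the least number $\Lambda\ge1$ such that
\begin{equation}\label{Lambda}
A\le\Lambda N^2 .
\end{equation}
Let $h$ be the largest Coxeter number of a simple factor of $\mathfrak g$. It is at most twice the rank for the classical algebras, and at most $30$ for the exceptional ones. Finally set
$$T(\sigma)=\max_{x\in\cC}\la x,\sigma x\ra,\qquad M_p(\sigma)=\frac{\int_Gu_\sigma^p\,dg}{\int_Gu_v^p\,dg}.$$
Recall the Fuchs--van de Graaf inequality $\|\sigma-|x\ra\la x|\|_1^2\le4(1-\la x,\sigma x\ra)$. Our main result is the following.

\begin{theorem}\label{main}
For every $G$, every $\pi$ and every density matrix $\sigma$,
\begin{equation}\label{main1}
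S(\sigma)-S(v)\ \ge\ \frac{1-T(\sigma)}{8(1+\Lambda)}\ \ge\ \frac1{32(h+1)}\min_{x\in\cC}\big\|\sigma-|x\ra\la x|\big\|_1^2 .
\end{equation}
Moreover, for every real $p>1$,
\begin{equation}\label{main2}
1-M_p(\sigma)\ \ge\ \frac{p-1}{p}\cdot\frac{1-T(\sigma)}{8(1+\Lambda)} .
\end{equation}
\end{theorem}

In particular, the entropy form of the conjecture holds on all compact connected groups, and the coherent states are the only minimizers. We know of no earlier stability estimate that covers all representations. The size of $\Lambda$ is described next.

\begin{proposition}\label{size}
\begin{enumerate}
\item[(i)] One always has $\Lambda\le h$. If $\lambda$ is regular, then $\Lambda\le2$.
\item[(ii)] $\Lambda=1$ for the representations $\mathrm{Sym}^m\C^n$ and $\bigwedge^k\C^n$ of $U(n)$.
\item[(iii)] $\Lambda\le2$ for the half-spin representations of $\mathrm{Spin}(2n)$.
\item[(iv)] $\Lambda(\pi_1\otimes\pi_2)\le\max\{\Lambda(\pi_1),\Lambda(\pi_2)\}$ for representations of $G_1\times G_2$.
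\end{enumerate}
\end{proposition}

Thus one may take $c_{n,m}=1/64$ in Theorem C.

\begin{remark}\label{opt}
The order $1/h$ is optimal. For $G=SO(n)$ acting on $\C^n$, where $h\sim n$, a real unit vector $e$ satisfies $T(e)=\frac12$ and
$$S(e)-S(v)=\frac1{2n}+O(n^{-2}),\qquad 1-M_p(e)=\frac{p(p-1)}{2n}+O_p(n^{-2}).$$
This is verified in Section 3.3. The power of $1-T$ in \eqref{main2} is also optimal whenever there are non-coherent unit vectors, because $M_p$ is a $C^2$ function of the vector and is maximal on $\cC$.
\end{remark}

The case $p=2$ has an application to property testing. Let $P$ be the orthogonal projection of $V\otimes V$ onto the irreducible subspace generated by $v\otimes v$. By Schur's lemma,
\begin{equation}\label{M2}
M_2(\psi)=\|P(\psi\otimes\psi)\|^2 .
\end{equation}
So $M_2(\psi)$ is the acceptance probability of the measurement $\{P,1-P\}$ on two copies of $\psi$. This projection was used to detect entanglement in \cite{OK}. For product states the measurement is the product test, whose dimension-free soundness is due to Harrow and Montanaro \cite{HM}. For pure fermionic Gaussian states, the test of Bittel, Mele, Eisert and Leone \cite{BMEL} uses a number of copies that is polynomial in the number of modes.

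\begin{theorem}\label{test}
The measurement $\{P,1-P\}$ accepts every coherent state. It rejects a pure state $\psi$ with $T(\psi)\le1-\varepsilon^2$ with probability at least $\varepsilon^2/(4(1+\Lambda))$. This probability is at least $\varepsilon^2/8$ for the Slater determinants in $\bigwedge^k\C^n$, and at least $\varepsilon^2/12$ for the pure Gaussian states of given parity on $n$ fermionic modes.
\end{theorem}

Hence $O(\varepsilon^{-2})$ copies suffice in both problems, for all $n$ and $k$. This order cannot be lowered, since $m$ copies of two states with fidelity $1-\varepsilon^2$ have fidelity $(1-\varepsilon^2)^m$.

The method also gives \eqref{conj} for a larger class of functions, which includes $-t^p$ with $0<p<1$.

\begin{theorem}\label{convex}
Let $\Phi\in C[0,1]\cap C^2(0,1]$, and suppose that $t^2\Phi''(t)$ is nonnegative and nondecreasing. Then \eqref{conj} holds for every $G$, $\pi$ and $\sigma$.
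\end{theorem}

We do not settle \eqref{conj} for arbitrary convex $\Phi$.

\medskip
We now describe the proof. For the Sobolev inequality, Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} passed from a local stability estimate to a global one by rearrangements. Chen, Lu, Tang and Wang \cite{CLTW} observed that a continuous flow which lowers the deficit and approaches the optimizers can do the same job. They used the CR Yamabe flow on the Heisenberg group, where the rearrangement inequalities fail. This is the idea we follow; see \cite{AF} for another recent use of it.

Our flow is random, and it lowers the deficit in expectation. It belongs to a family indexed by $p$. The member $p=1$ describes a continuous simultaneous measurement of all generators of $G$, and is known to drive states towards $\cC$; see Khasin and Kosloff \cite{KK} and Jackson and Caves \cite{JC}. The main point is an exact formula for the evolution of $M_p$ (Lemma \ref{identity}). It is related in spirit to Carlen's identities \cite{Ca} and to the summation of second variations by Frank and Lieb \cite{FL}. The local estimate is needed only for $p=2$. It comes from one well-chosen element among Kostant's quadratic equations for $\cC$ (see \cite{Lic}).

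Section 2 constructs the flow and deduces Theorems \ref{main} and \ref{test} from the local estimate and Proposition \ref{size}. Section 3 proves these two results and Remark \ref{opt}. Section 4 contains the proof of Theorem \ref{convex}.

\section{From the local stability to the global stability}

Let $\Sph$ be the unit sphere of $V$. The following lemma is proved in Section 3. It is a stability estimate as long as $T(\psi)$ stays away from $0$.

\begin{lemma}\label{local}
For every $\psi\in\Sph$,
$$1-M_2(\psi)\ge\frac{T(\psi)\,(1-T(\psi))}{1+\Lambda}.$$
\end{lemma}

\subsection{The measurement flow}
Let $(Z_a)$ be an orthonormal basis of $\mathfrak g$. The operators $X_a=i\,d\pi(Z_a)$ are self-adjoint. Put $\kappa=2\lambda\cdot\varrho$, and let $(\eta_j)$ be an orthonormal basis of the real vector space in which the weights lie. We use the standard Casimir formulas
\begin{align}
\sum_aX_a^2&=\sum_jH_{\eta_j}^2+2H_\varrho+2\sum_{\alpha>0}F_\alpha E_\alpha=|\lambda|^2+\kappa,\label{cas}\\
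\Omega:=\sum_aX_a\otimes X_a&=\sum_jH_{\eta_j}\otimes H_{\eta_j}+\sum_{\alpha>0}(E_\alpha\otimes F_\alpha+F_\alpha\otimes E_\alpha).\label{omega}
\end{align}
The operator $\Omega$ commutes with $\pi\otimes\pi$, and $\Omega(v\otimes v)=|\lambda|^2v\otimes v$. Hence
\begin{equation}\label{kostant}
\Omega P=|\lambda|^2P,\qquad\Omega(x\otimes x)=|\lambda|^2\,x\otimes x\quad(x\in\cC).
\end{equation}

For $\psi\in\Sph$ define
$$\mu_a=\la\psi,X_a\psi\ra,\qquad\cV(\psi)=|\lambda|^2-|\mu|^2,\qquad R_\psi=|\lambda||\mu|-\sum_a\mu_aX_a .$$
The operator $\sum\mu_aX_a$ is conjugate under $\pi(G)$ to $H_\eta$, for a dominant $\eta$ with $|\eta|=|\mu|$. Its largest eigenvalue is $\lambda\cdot\eta\le|\lambda||\mu|$. Therefore
\begin{equation}\label{R}
R_\psi\ge0,\qquad\la\psi,R_\psi\psi\ra=|\mu|(|\lambda|-|\mu|),
\end{equation}
and so $\cV\ge0$. If $\cV(\psi)=0$, then $\eta=\lambda$ and $\psi$ is conjugate to a vector of $\ker N=\C v$. Thus $\cV$ vanishes only on $\cC$, as is well known \cite{DF}.

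For a function $W$ on $V\setminus\{0\}$ write
$$\partial_aW(\psi)=\frac d{ds}\Big|_{s=0}W(e^{sX_a}\psi),\qquad\partial_a'W(\psi)=\frac d{ds}\Big|_{s=0}W(e^{isX_a}\psi).$$
We regard functions on $\Sph$ as homogeneous of degree zero. Then $\partial_a$ is the smooth vector field $\psi\mapsto(X_a-\mu_a)\psi$ on $\Sph$. For $p\ge1$, the \emph{$p$-flow} is the solution of the Stratonovich equation
\begin{equation}\label{flow}
d\psi_t=\sum_a\big(X_a-\mu_a(\psi_t)\big)\psi_t\circ\big(dB^a_t+2p\,\mu_a(\psi_t)\,dt\big),
\end{equation}
where the $B^a$ are independent Brownian motions. Since $\Sph$ is compact, the solution exists for all times and has continuous paths. Its generator is
$$\cL_p=\frac12\sum_a\partial_a^2+2p\sum_a\mu_a\partial_a .$$
By It\^o's formula, $W(\psi_t)-\int_0^t\cL_pW(\psi_s)\,ds$ is a martingale for every $W\in C^2(\Sph)$.

\begin{lemma}\label{identity}
Let $p\ge1$, $x\in\cC$ and $u(\psi)=|\la x,\psi\ra|^2/\|\psi\|^2$. Then on $\Sph$
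\begin{equation}\label{pointwise}
\cL_pu^p=\frac12\sum_a(\partial_a')^2u^p+2p(p-1)\,\cV u^p .
\end{equation}
Moreover $M_p\in C^2(\Sph)$ and
\begin{equation}\label{evol}
\cL_pM_p=2p(p-1)\,\cV M_p .
\end{equation}
\end{lemma}

\begin{proof}
Put $f=\la x,\psi\ra$. Where $f\neq0$, put $w_a=\la x,X_a\psi\ra/f$. By \eqref{kostant},
$$\sum_aw_a^2=f^{-2}\la x\otimes x,\Omega(\psi\otimes\psi)\ra=|\lambda|^2 .$$
Taking real parts gives
\begin{equation}\label{null}
|\re w|^2-|\im w|^2=|\lambda|^2 .
\end{equation}
For a local branch of the logarithm, $\partial_a\log f=w_a$ and $\partial_a'\log f=iw_a$. By \eqref{cas},
$$\sum_a\partial_a^2\log f=-\sum_a(\partial_a')^2\log f=\sum_a\Big(\frac{\la x,X_a^2\psi\ra}f-w_a^2\Big)=\kappa .$$
Since $|f|^{2p}=\exp(2p\re\log f)$, we get
\begin{align*}
\sum_a\partial_a^2|f|^{2p}&=\big(4p^2|\re w|^2+2p\kappa\big)|f|^{2p},\\
\sum_a(\partial_a')^2|f|^{2p}&=\big(4p^2|\im w|^2-2p\kappa\big)|f|^{2p}.
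\end{align*}
We subtract and use \eqref{null}:
\begin{equation}\label{wave}
\sum_a\big(\partial_a^2-(\partial_a')^2\big)|f|^{2p}=4p\,(p|\lambda|^2+\kappa)\,|f|^{2p}.
\end{equation}
The function $z\mapsto|z|^{2p}$ is $C^2$ on $\C$, so \eqref{wave} extends by continuity to the hyperplane $f=0$.

Now write $|f|^{2p}=u^p\,r$ with $r=\|\psi\|^{2p}$. Then $\partial_a'r=0$, and on $\Sph$
$$\partial_ar=2p\mu_a,\qquad\sum_a\partial_a^2r=4p(|\lambda|^2+\kappa)+4p(p-1)|\mu|^2 .$$
Inserting this in \eqref{wave} gives \eqref{pointwise}.

Finally we integrate \eqref{pointwise} over $x=\pi(g)v$. Since $e^{isX_a}\in\pi(G)$ and $M_p$ is invariant under $\pi(G)$, we have $\partial_a'M_p=0$. This gives \eqref{evol}.
\end{proof}

\begin{lemma}\label{limit}
Let $p>1$. For every starting point, the $p$-flow almost surely has a limit point in $\cC$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{evol},
$$\E M_p(\psi_t)-M_p(\psi_0)=2p(p-1)\,\E\int_0^t(\cV M_p)(\psi_s)\,ds .$$
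The function $M_p$ is continuous and strictly positive on $\Sph$. Hence $\E\int_0^\infty\cV(\psi_s)\,ds<\infty$, and $\liminf_{t\to\infty}\cV(\psi_t)=0$ almost surely. The claim follows because $\Sph$ is compact and $\cV$ vanishes only on $\cC$.
\end{proof}

\subsection{Global stability for $p=2$}

\begin{proposition}\label{two}
For every $\psi\in\Sph$,
$$1-M_2(\psi)\ge\frac{1-T(\psi)}{4(1+\Lambda)}.$$
\end{proposition}

\begin{proof}
If $T(\psi)\ge\frac12$, this follows from Lemma \ref{local}. Let $T(\psi)<\frac12$, and start the $2$-flow at $\psi$. The function $T$ is continuous and equals $1$ on $\cC$. By Lemma \ref{limit}, the first time $\tau$ at which $T(\psi_t)=\frac12$ is almost surely finite. By \eqref{evol}, $1-M_2(\psi_t)$ is a bounded supermartingale. Optional stopping and Lemma \ref{local} give
$$1-M_2(\psi)\ge\E\big[1-M_2(\psi_\tau)\big]\ge\frac1{4(1+\Lambda)} .\qedhere$$
\end{proof}

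Theorem \ref{test} follows from \eqref{M2}, Proposition \ref{two} and Proposition \ref{size}. Indeed, the coherent states of $\bigwedge^k\C^n$ are the Slater determinants, and those of a half-spin representation are the pure Gaussian states of the corresponding parity.

\subsection{From $p=2$ to arbitrary exponents}

\begin{proposition}\label{compare}
For every $p>1$ and $\psi\in\Sph$,
$$1-M_p(\psi)\ge\frac{p-1}{2p}\,\big(1-M_2(\psi)\big).$$
\end{proposition}

\begin{proof}
Put $q=1-M_2\in[0,1]$. We first show that
\begin{equation}\label{Lq}
\cL_pq\ge-4p\,\cV .
\end{equation}
Fix $\psi\in\Sph$. Let $\widetilde R=R_\psi\otimes1+1\otimes R_\psi$ and $Q=1-P$, and write $[B]=\la\psi\otimes\psi,B(\psi\otimes\psi)\ra$. The operator $\widetilde R$ is nonnegative and commutes with $Q$. By \eqref{R},
$$0\le[\widetilde RQ]\le[\widetilde R]=2|\mu|(|\lambda|-|\mu|)\le\cV .$$
By \eqref{M2} and homogeneity, $q(e^{-sR_\psi}\psi)=[e^{-2s\widetilde R}Q]/[e^{-2s\widetilde R}]$. Differentiating at $s=0$ gives
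$$\sum_a\mu_a\partial_aq=2[\widetilde R]\,q-2[\widetilde RQ].$$
Hence
$$-2\cV(1-q)\le\sum_a\mu_a\partial_aq\le2\cV q .$$
By \eqref{evol} with exponent $2$,
$$\cL_pq=-4\cV(1-q)+2(p-2)\sum_a\mu_a\partial_aq .$$
The right side is at least $-4\cV$ when $1<p\le2$, and at least $-4(p-1)\cV$ when $p\ge2$. This proves \eqref{Lq}.

Now let $\Theta=M_p-1+\frac{p-1}{2p}\,q$. This function vanishes on $\cC$. By \eqref{evol} and \eqref{Lq},
$$\cL_p\Theta\ge2(p-1)\,\cV\,(pM_p-1).$$
Where $\Theta>0$ we have $M_p>1-\frac{p-1}{2p}>\frac1p$, and so $\cL_p\Theta\ge0$ there.

Suppose that $\Theta(\psi)>0$. Start the $p$-flow at $\psi$, and let $\tau$ be the first time at which $\Theta(\psi_t)=\frac12\Theta(\psi)$. By Lemma \ref{limit}, $\tau$ is almost surely finite. The process $\Theta(\psi_{t\wedge\tau})$ is a bounded submartingale, so
$$\Theta(\psi)\le\E\,\Theta(\psi_\tau)=\tfrac12\Theta(\psi).$$
This is a contradiction. Therefore $\Theta\le0$, which is the assertion.
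\end{proof}

Propositions \ref{two} and \ref{compare} prove \eqref{main2} for pure states.

\subsection{From pure states to arbitrary states}
Let $\sigma$ be a density matrix on $V$, and let $\Psi\in V\otimes\C^d$ be a unit vector whose partial trace is $\sigma$. The group $G\times U(d)$ acts irreducibly on $V\otimes\C^d$. Its coherent states are the vectors $x\otimes y$ with $x\in\cC$ and $\|y\|=1$. By Proposition \ref{size} (ii) and (iv), the constant \eqref{Lambda} of this representation is at most $\Lambda(\pi)$.

For each $x$ we can write $\la x\otimes y,\Psi\ra=\la y,\Psi_x\ra$, where $\|\Psi_x\|^2=\la x,\sigma x\ra$. Maximizing over $y$ gives $T(\Psi)=T(\sigma)$. Averaging over the unit sphere gives
$$\int|\la y,\Psi_x\ra|^{2p}\,dy=c_{p,d}\,\la x,\sigma x\ra^p,$$
with a constant that cancels in the quotient defining $M_p$. Hence $M_p(\Psi)=M_p(\sigma)$, and \eqref{main2} for $\sigma$ follows from \eqref{main2} for $\Psi$.

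Finally, $M_1(\sigma)=1$ and
$$\lim_{p\downarrow1}\frac{1-M_p(\sigma)}{p-1}=S(\sigma)-S(v).$$
This yields the first inequality in \eqref{main1}. The second follows from $\Lambda\le h$ and the Fuchs--van de Graaf inequality. Theorem \ref{main} is thus reduced to Lemma \ref{local} and Proposition \ref{size}.

\section{Local stability for pure states}

\subsection{Proof of Lemma \ref{local}}
Write $T=T(\psi)$, and note that $T\ge1/d>0$. The functions $M_2$ and $T$ are invariant under $\pi(G)$ and under phases. So we may assume that
$$\psi=\sqrt T\,v+\phi,\qquad\phi\perp v,\qquad\|\phi\|^2=1-T .$$
For $z\in\C$, the operator $zF_\alpha-\bar zE_\alpha$ lies in $d\pi(\mathfrak g)$. Hence $s\mapsto|\la e^{s(zF_\alpha-\bar zE_\alpha)}v,\psi\ra|^2$ is maximal at $s=0$. Its derivative there is $2\sqrt T\re(\bar z\la F_\alpha v,\psi\ra)$, and so
\begin{equation}\label{orth}
\la F_\alpha v,\psi\ra=0\qquad\text{for all }\alpha>0 .
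\end{equation}

Let $\chi\in v^\perp$ solve $N\chi=\phi$, and put $\Xi=(|\lambda|^2-\Omega)(v\otimes\chi)$. Then $P\Xi=0$ by \eqref{kostant}. By \eqref{omega} and $E_\alpha v=0$,
$$\Xi=v\otimes\phi-\sum_{\alpha>0}F_\alpha v\otimes E_\alpha\chi .$$
The vectors $v$ and $F_\alpha v$ have distinct weights, and $\|F_\alpha v\|^2=\lambda\cdot\alpha$. Therefore \eqref{Lambda} gives
$$\|\Xi\|^2=\|\phi\|^2+\la\chi,A\chi\ra\le(1+\Lambda)(1-T).$$
On the other hand, by \eqref{orth} the sum over $\alpha$ is orthogonal to $\psi\otimes\psi$. Thus
$$\la\Xi,(1-P)(\psi\otimes\psi)\ra=\la\Xi,\psi\otimes\psi\ra=\sqrt T\,(1-T).$$
The Cauchy--Schwarz inequality and \eqref{M2} now give
$$T(1-T)^2\le(1+\Lambda)(1-T)\big(1-M_2(\psi)\big),$$
which proves the lemma. \qed

\subsection{Proof of Proposition \ref{size}}
(i) The operators $A$ and $N$ preserve weight spaces. It is therefore enough to check \eqref{Lambda} on a unit vector $\chi$ of weight $\lambda-\nu$ with $\nu\ne0$. On this vector $N$ acts by $\lambda\cdot\nu>0$. If $E_\alpha\chi\ne0$, then $N\ge0$ forces $\lambda\cdot\alpha\le\lambda\cdot\nu$. By \eqref{cas},
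$$\sum_{\alpha>0}\|E_\alpha\chi\|^2=(\lambda+\varrho)\cdot\nu-\tfrac12|\nu|^2 .$$
Hence
$$\la\chi,A\chi\ra\le(\lambda\cdot\nu)\,(\lambda\cdot\nu+\varrho\cdot\nu).$$

By the Poincar\'e--Birkhoff--Witt theorem, $V$ is spanned by ordered monomials in the $F_\beta$ applied to $v$. Choose the order so that the roots with $\lambda\cdot\beta=0$ act first. For these roots $F_\beta v=0$. So $\nu$ is a sum of positive roots $\beta$ with $\lambda\cdot\beta>0$, and we obtain
$$\Lambda\le1+\max_{\beta>0,\ \lambda\cdot\beta>0}\frac{\varrho\cdot\beta}{\lambda\cdot\beta}.$$
Let $\beta^\vee=2\beta/|\beta|^2$. Then $\lambda\cdot\beta^\vee$ is a positive integer, while $\varrho\cdot\beta^\vee$ is the height of a coroot and is at most $h-1$. This gives $\Lambda\le h$. If $\lambda$ is regular, then $\lambda-\varrho$ is dominant and the maximum is at most $1$.

\smallskip
In (ii) and (iii) we use the inner product for which the usual weights $\epsilon_1,\dots,\epsilon_n$ are orthonormal. We write $a_j^*,a_j$ for the creation and annihilation operators and put $n_j=a_j^*a_j$.

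\smallskip
(ii) On $\mathrm{Sym}^m\C^n$ we have $\lambda=m\epsilon_1$. The roots that contribute to $A$ are $\epsilon_1-\epsilon_j$ with $j>1$, and $E_\alpha=a_1^*a_j$. Put $\ell=m-n_1$. Then
$$N=m\ell,\qquad A=m\sum_{j>1}n_j(n_1+1)=m\ell(m-\ell+1)\le N^2 .$$
On $\bigwedge^k\C^n$ we have $\lambda=\epsilon_1+\dots+\epsilon_k$. The contributing roots are $\epsilon_i-\epsilon_j$ with $i\le k<j$, and $E_\alpha=a_i^*a_j$. Then
$$N=\sum_{i\le k}(1-n_i)=\sum_{j>k}n_j,\qquad A=\sum_{i\le k<j}(1-n_i)n_j=N^2 .$$

(iii) The two half-spin representations differ by an automorphism, so we consider the even part of the fermionic Fock space. The vacuum has highest weight $\lambda=\frac12\sum\epsilon_i$. The contributing roots are $\epsilon_i+\epsilon_j$ with $i<j$, and $E_\alpha=a_ja_i$. Put $\ell=\sum n_i$. Then
$$N=\frac\ell2,\qquad A=\sum_{i<j}n_in_j=\frac{\ell(\ell-1)}2\le2N^2 .$$

(iv) We use the orthogonal sum of the two inner products. Then $A=A_1+A_2$ and $N=N_1+N_2$, where $N_1$ and $N_2$ commute and are nonnegative. So $N_1^2+N_2^2\le N^2$, and the claim follows. \qed

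\subsection{Optimality of the order $1/h$}
Let $G=SO(n)$ with $n\ge3$, $V=\C^n$, $v=(e_1+ie_2)/\sqrt2$ and $e=e_1$. Then $u_e(g)=\frac12(g_{11}^2+g_{12}^2)$, so $T(e)=\frac12$. The first row of $g$ is uniformly distributed on the sphere, whence
$$\int_Gu_e^p\,dg=2^{-p}\,\frac{\Gamma(p+1)\Gamma(\frac n2)}{\Gamma(p+\frac n2)} .$$
For a positive integer $p$, the vector $v^{\otimes p}$ generates the representation on harmonic polynomials of degree $p$. By Schur's lemma, $\int u_v^p\,dg$ is the reciprocal of its dimension:
$$\int_Gu_v^p\,dg=\frac{\Gamma(p+1)\Gamma(n-1)}{(2p+n-2)\,\Gamma(p+n-2)} .$$
Both sides are bounded and holomorphic in $\re p>0$. Since they agree at the positive integers, they agree everywhere by the Blaschke condition. Thus
$$M_p(e)=2^{1-p}\,\frac{\Gamma(\frac n2)\,\Gamma(n+p-2)}{\Gamma(\frac n2+p-1)\,\Gamma(n-1)} .$$
Differentiating at $p=1$ gives
$$S(e)-S(v)=\log2+\frac{\Gamma'}{\Gamma}\Big(\frac n2\Big)-\frac{\Gamma'}{\Gamma}(n-1).$$
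Stirling's expansion now gives the formulas of Remark \ref{opt}.

\section{Other convex functions by the flow method}

In this section we prove Theorem \ref{convex}. Write $\omega(t)=t^2\Phi''(t)$.

We begin with two reductions. By convexity of $\Phi$, it is enough to consider pure states. Next, choose continuous nondecreasing functions $\zeta_k\ge0$ that vanish near $0$ and increase to $1$ on $(0,1]$. Put
$$\Phi_k(t)=\Phi(1)+\Phi'(1)(t-1)+\int_t^1(s-t)\,\zeta_k(s)\Phi''(s)\,ds .$$
These functions satisfy the hypotheses, belong to $C^2[0,1]$ and increase to $\Phi$. So we may assume that $\Phi\in C^2[0,1]$.

Let $W(\psi)=\int_G\Phi(u_\psi)\,dg$. We claim that
\begin{equation}\label{sub}
\cL_1W\ge2(|\lambda|-|\mu|)^2\int_G\omega(u_\psi)\,dg\qquad\text{on }\Sph .
\end{equation}
Fix $\psi\in\Sph$, and keep the notation $u,f,w$ of Lemma \ref{identity}. We have $\partial_au=2u(\re w_a-\mu_a)$ and $\partial_a'u=-2u\im w_a$. By \eqref{pointwise} with $p=1$, the chain rule and \eqref{null},
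\begin{align*}
\cL_1\Phi(u)-\frac12\sum_a(\partial_a')^2\Phi(u)&=2\omega(u)\big(|\re w-\mu|^2-|\im w|^2\big)\\
&=2\omega(u)\Big((|\lambda|-|\mu|)^2+2\re\frac{\la x,R_\psi\psi\ra}{f}\Big).
\end{align*}
Both sides extend continuously to $f=0$. We integrate over $x=\pi(g)v$ and use $\partial_a'W=0$. This gives
\begin{equation}\label{split}
\cL_1W=2(|\lambda|-|\mu|)^2\int_G\omega(u_\psi)\,dg-2J'(0),
\end{equation}
where
$$J(z)=\int_G\Gamma_\Phi\big(|\la\pi(g)v,e^{-zR_\psi}\psi\ra|^2\big)\,dg,\qquad\Gamma_\Phi(t)=\int_0^ts\,\Phi''(s)\,ds,$$
and $J'(0)$ is the derivative along the positive real axis.

Since $R_\psi\ge0$, the function $J$ is defined, continuous and bounded on $\re z\ge0$. The function $s\mapsto\Gamma_\Phi(e^s)$ has derivative $\omega(e^s)$, so it is nondecreasing and convex. The integrand of $J$ is obtained by applying it to the logarithm of the squared modulus of a holomorphic function of $z$. Hence $J$ is subharmonic.

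For real $\theta$, the operator $e^{-i\theta R_\psi}$ is an element of $\pi(G)$ times a phase. Therefore $J$ depends only on $\re z$. It is thus a bounded convex function on $[0,\infty)$, and so it is nonincreasing. This shows that $J'(0)\le0$, and \eqref{sub} follows from \eqref{split}.

We apply \eqref{sub} first to $\Phi(t)=t^2$. As in Lemma \ref{limit}, it gives
$$\E\int_0^\infty\big(|\lambda|-|\mu(\psi_t)|\big)^2\,dt<\infty$$
along the $1$-flow. So this flow almost surely has a limit point in $\cC$.

For general $\Phi$, inequality \eqref{sub} shows that $W(\psi_t)$ is a bounded submartingale. It converges almost surely, and its limit must be $W(v)$. Hence $W(\psi_0)\le W(v)$ for every $\psi_0\in\Sph$, and Theorem \ref{convex} is proved. \qed

\end{document}
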